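\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\def\IK{{\mathbb K}}
\def\IC{{\mathbb C}}
\def\ID{{\mathbb D}}
\def\oC{\hat{\IC}}
\def\zbar{{\overline z}}
\def\mA{{\cal A}}
\def\mE{{\mathsf E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\title{Diffeomorphic approximation of mappings of finite distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the Ball--Evans approximation problem for the conformal energies
\[ \int_\Omega \mA(\IK(z,f))\,\eta(z)\,dz \]
of planar mappings, including the $L^p$ and exponential means of distortion. Every homeomorphism $f$ of finite energy between arbitrary plane domains is a limit of diffeomorphisms which have the same image and the same boundary values, and whose energy densities converge in $L^1$. This was known for $\mA(t)=t$, where the energy is a Dirichlet integral of $f^{-1}$. Consequently these problems have no Lavrentiev gap between diffeomorphisms and homeomorphisms. The approximation also holds for stored energies such as $\IK^p+|Df|^{2p/(p+1)}-\log J$, which are polyconvex and blow up as the Jacobian tends to zero. The proof mollifies the distortion tensor in place of the mapping, and uses the Reich--Strebel inequality to find a diffeomorphism whose tensor lies below the mollified one, up to a small error.
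\end{abstract}

\section{Introduction}

In \cite{B1} and \cite{B2} Ball asked, following Evans, whether Sobolev homeomorphisms can be approximated by smooth or piecewise affine ones. The question comes from nonlinear elasticity. There one needs the energies to converge as well, although the integrand is not convex and is singular at zero Jacobian. The conformal energies of \cite{AIMO,MY1} have both of these features.

Let $\Omega,\Omega'\subset\IC$ be domains. A homeomorphism $f$ of $\Omega$ onto $\Omega'$ has finite distortion if $f\in W^{1,1}_{loc}$, its Jacobian $J_f$ is non-negative, and $Df=0$ almost everywhere on $\{J_f=0\}$. Its distortion is
\[ \IK_f=\IK(z,f)=\frac{|f_z|^2+|f_\zbar|^2}{|f_z|^2-|f_\zbar|^2}=\frac{|Df|^2}{2J_f}, \]
where $|\cdot|$ is the Hilbert--Schmidt norm, and $\IK_f=1$ where $J_f=0$. Let $\mA:[1,\infty)\to[1,\infty)$ be convex and increasing. Let $\eta$ be a {\em weight}, by which we mean a positive measurable function with $\eta$ and $1/\eta$ locally bounded in $\Omega$. The conformal energy is
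\begin{equation}\label{energy}
\mE_{\mA,\eta}(f)=\int_\Omega\mA(\IK(z,f))\,\eta(z)\,dz .
\end{equation}

\begin{problem}\label{prob}
Suppose $\mE_{\mA,\eta}(f)<\infty$. Are there diffeomorphisms $f_j$ of $\Omega$ onto $\Omega'$, with the boundary values of $f$, such that $f_j\to f$ and $\mE_{\mA,\eta}(f_j)\to\mE_{\mA,\eta}(f)$?
\end{problem}

The principal cases are $\mA(t)=t^p$ and $\mA(t)=e^{\alpha t}$. Martin and Yao \cite{MY1} minimise (\ref{energy}) over homeomorphisms of finite distortion in the disk, and over diffeomorphisms on closed surfaces. A negative answer would leave room for the infima over these two classes to differ. Such a difference is called a Lavrentiev gap, and gaps do occur in planar elasticity under mixed boundary conditions \cite{FHM}.

For Sobolev norms the planar question is settled. Iwaniec, Kovalev and Onninen \cite{IKO} treated $W^{1,p}$ for $1<p<\infty$, Hencl and Pratelli \cite{HP} treated $W^{1,1}$, and Campbell \cite{C} treated Orlicz--Sobolev spaces. Bi-Lipschitz and bi-$W^{1,1}$ maps are approximated together with their inverses in \cite{DP} and \cite{P}. If $\mA(t)=t$ and $\eta\equiv1$, then (\ref{energy}) is half the Dirichlet integral of $f^{-1}$, and \cite{IKO} answers Problem \ref{prob}. For $\mA(t)=t^p$ with $p>1$, the energy is convex in neither $Df$ nor $Df^{-1}$, and Sobolev convergence does not control it. In the exponential case one may truncate the Beltrami coefficient, but this changes the boundary values. The regularity theorems of \cite{GT,MY1,MY2} concern minimisers and stationary points, and not general mappings of finite energy. To our knowledge Problem \ref{prob} was open in both principal cases.

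\medskip

In this article we answer it affirmatively, for all domains and all weights. We assume that for some $p\geq1$ and $c_0,c_1>0$,
\begin{equation}\label{growth}
c_0\,t^p\leq\mA(t),\qquad t\mA'(t)\leq c_1\,\mA(t)^{5/4},
\end{equation}
and we put $q=2p/(p+1)$. The first condition holds with $p=1$ for every non-constant $\mA$. The second is much weaker than the doubling condition $t\mA'\leq c_1\mA$ of \cite{MY1}, and admits powers, exponentials and iterated exponentials.

\subsection{The distortion tensor.}

Suppose that $\IK_f\in L^1_{loc}(\Omega)$. Then $h=f^{-1}$ lies in $W^{1,2}_{loc}(\Omega')$ and has finite distortion \cite{HK1}. It is therefore differentiable almost everywhere and satisfies Lusin's condition ${\cal N}$, see \cite{HK2}. By the area formula, $h$ maps the set where it is not differentiable or where $J_h=0$ onto a null set. Hence $f$ is differentiable almost everywhere, with $Df$ in the group $GL^+$ of real $2\times2$ matrices of positive determinant, and
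\begin{equation}\label{cov}
\int_\Omega\Theta(z,Df)\,dz=\int_{\{J_h>0\}}\Theta\big(h,(Dh)^{-1}\big)\,J_h\,dw
\end{equation}
for Borel functions $\Theta\geq0$.

The {\em distortion tensor} of $f$ is $G_f=Df^tDf/J_f$. It has determinant $1$ and trace $2\IK_f$. Inequalities between symmetric matrices are meant in the sense of quadratic forms, so $f$ is $K$-quasiconformal exactly when $G_f\leq KI$ almost everywhere. If $\mu=\mu_f=f_\zbar/f_z$ and $e\in\IC$ is a unit vector, then
\begin{equation}\label{Gmu}
\langle G_fe,e\rangle=\frac{|e+\mu\bar e|^2}{1-|\mu|^2}=\IK_f+2\re\Big(\frac{\mu}{1-|\mu|^2}\,\bar e^{\,2}\Big).
\end{equation}
For quasiconformal maps the chain rule reads
\begin{equation}\label{chain}
G_{k\circ g}=Dg^t\,(G_k\circ g)\,Dg\,/J_g .
\end{equation}
Since $Dh=0$ almost everywhere on $\{J_h=0\}$, formula (\ref{cov}) gives, for $\chi\in C_0(\Omega)$,
\begin{equation}\label{push}
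\int\chi\,G_f\,dz=\int\chi(h)\,(\adj Dh)^t\adj Dh\;dw,\qquad
2\int\chi\,\IK_f\,dz=\int\chi(h)\,|Dh|^2\,dw .
\end{equation}
Here and below $C_0$ denotes continuous functions of compact support.

Fix a smooth probability density $\rho$ supported in the unit disk $\ID$. A {\em radius function} is a smooth function $r$ on $\Omega$ with $0<r\leq\min\{1,\frac12\dist(z,\partial\Omega)\}$ and $|\nabla r|\leq\frac12$. For $u\in L^1_{loc}(\Omega)$ we define the continuous function
\[ u_r(z)=\int_\ID u(z+r(z)y)\,\rho(y)\,dy . \]

\subsection{Approximation and the Lavrentiev gap.}

Our main result is the following.

\begin{theorem}\label{main} (Approximation in energy)
Let $\mA$ satisfy (\ref{growth}) and let $\eta$ be a weight. Let $f:\Omega\to\Omega'$ be a homeomorphism of finite distortion with $\mA(\IK_f)\in L^1_{loc}(\Omega)$, and let $h=f^{-1}$. Then there are $C^\infty$-diffeomorphisms $f_j$ of $\Omega$ onto $\Omega'$, with inverses $h_j$, such that
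\begin{enumerate}
\item[(i)] $f_j-f\to0$ and $h_j-h\to0$ uniformly, and for each $j$ these differences tend to $0$ at the boundaries of $\Omega$ and $\Omega'$;
\item[(ii)] $\displaystyle\int_\Omega\big|\mA(\IK_{f_j})-\mA(\IK_f)\big|\,\eta\,dz\to0$;
\item[(iii)] $\displaystyle\int_\Omega\big(|Df_j-Df|^q+|\log J_{f_j}-\log J_f|\big)\,dz+\int_{\Omega'}|Dh_j-Dh|^2\,dw\to0$.
\end{enumerate}
\end{theorem}

No regularity of the domains or of the boundary values is assumed. There is no loss in the exponent, either for $t^p$ or for $e^{\alpha t}$.

Theorem \ref{main} comes from a pointwise statement which does not involve $\mA$. The mollification of $f$ need not be injective, and the mollification of $G_f$ need not have determinant $1$. Nevertheless the latter is, up to a small error, an upper bound for the tensor of a diffeomorphism.

\begin{theorem}\label{moll} (Mollification of the distortion)
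Let $f:\Omega\to\Omega'$ be a homeomorphism of finite distortion with $\IK_f\in L^1_{loc}(\Omega)$, and let $\eps:\Omega\to(0,\infty)$ be continuous. Then there are a radius function $r\leq\eps$ and a $C^\infty$-diffeomorphism $g$ of $\Omega$ onto $\Omega'$ such that, everywhere in $\Omega$,
\begin{equation}\label{pointwise}
|g-f|<\eps,\qquad G_g\leq(G_f)_r+\sqrt r\,(\IK_f)_r\,I .
\end{equation}
\end{theorem}

We give two consequences. The first concerns the boundary value problem of \cite{AIMO,MY1}.

\begin{theorem}\label{lav} (No Lavrentiev gap)
Let $\Omega,\Omega'$ be bounded, let $\mA$ satisfy (\ref{growth}), and let $\eta$ be a weight. Let $f_0:\Omega\to\Omega'$ be a homeomorphism of finite energy which extends to a homeomorphism of the closures. Consider the homeomorphisms $f:\overline\Omega\to\overline{\Omega'}$ of finite distortion with $f=f_0$ on $\partial\Omega$. The infimum of $\mE_{\mA,\eta}$ over this class equals its infimum over those members which are diffeomorphisms in $\Omega$.
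\end{theorem}

The second concerns energies which are not conformally invariant. For $A\in GL^+$ put $\IK(A)=|A|^2/(2\det A)$ and
\[ W_0(A)=\mA(\IK(A))+|A|^q+|\log\det A| . \]

\begin{theorem}\label{stored} (Stored energies)
Let $\mA$ satisfy (\ref{growth}). Let $f\in W^{1,1}_{loc}(\Omega)$ be a homeomorphism with $J_f>0$ almost everywhere and $W_0(Df)\in L^1(\Omega)$. Then the diffeomorphisms of Theorem \ref{main}, taken with $\eta\equiv1$, satisfy $W(Df_j)\to W(Df)$ in $L^1(\Omega)$ for every continuous $W:GL^+\to\mathbb R$ with $|W|\leq CW_0$.
\end{theorem}

For instance, on a bounded domain this applies to every finite-energy homeomorphism for
\begin{equation}\label{example}
W(A)=\IK(A)^p+|A|^q-\log\det A,\qquad 1\leq p<\infty .
\end{equation}
This function is polyconvex, isotropic and frame-indifferent, and it tends to $\infty$ as $\det A\to0$ or $|A|\to\infty$.

We remark that the method controls $\log J_f$, but not powers of $1/J_f$. It does not settle Ball's question for neo-Hookean energies such as $|Df|^2+J_f^{-s}$. Nor do we treat the monotone mappings with hairs which appear in the enlarged spaces of \cite{MY1}.

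\medskip

The proof of Theorem \ref{moll} starts from the observation that $(G_f)_r$ is nearly an average of the tensors of the maps $z\mapsto f(z+r(z)y)$. Section \ref{avg} treats such averages on a punctured sphere. It uses the Hahn--Banach variation of extremal quasiconformal theory, as in Hamilton \cite{Ha} and in Reich's work \cite{R} on factorising maps with identity boundary values. Extremal problems with a variable dilatation bound are classical; see \cite{Sh} and the references there. Section \ref{local} adapts two standard devices, the length--area estimate and the smoothing of Beltrami coefficients. The theorem of \cite{IKO} is an essential input in Section \ref{proofmoll}, and the treatment of $\log J_f$ in Section \ref{proofmain} follows M\"uller \cite{Mu}.

\section{Averaging on a punctured sphere}\label{avg}

Let $P\subset\oC$ be a finite set with at least four points, and let ${\cal Q}(P)$ be the space of integrable holomorphic quadratic differentials on $\oC\setminus P$. A quasiconformal homeomorphism $k$ of $\oC$ is {\em trivial} if it fixes $P$ pointwise and is homotopic to the identity on $\oC\setminus P$. We need two classical facts, for which see \cite{GL}.

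The first is the Reich--Strebel inequality \cite{RS}. For trivial $k$ and $\phi\in{\cal Q}(P)$,
\begin{equation}\label{RS}
2\,\Big|\int\frac{\mu_k}{1-|\mu_k|^2}\,\phi\,\Big|\leq\int(\IK_k-1)\,|\phi| .
\end{equation}

The second is the variational lemma. There are $t_0,C_1>0$, depending only on $P$, with the following property. If $\|\nu\|_\infty\leq t_0$ and $\int\nu\phi=0$ for all $\phi\in{\cal Q}(P)$, then there is a trivial $k$ with
\begin{equation}\label{var}
\|\mu_k-\nu\|_\infty\leq C_1\|\nu\|_\infty^2 .
\end{equation}
This is the implicit function theorem for the projection of Beltrami coefficients to Teichm\"uller space. That projection is a holomorphic submersion, and the kernel of its derivative at $0$ is the annihilator of ${\cal Q}(P)$.

\begin{lemma}\label{average}
Let $Z\subset\oC$ be a finite set with at least four points. Let $F_1,\dots,F_N$ be quasiconformal homeomorphisms of $\oC$ which agree on $Z$ and are isotopic relative to $Z$. Let $\sigma=\sum\alpha_jG_{F_j}$, where $\alpha_j\geq0$ and $\sum\alpha_j=1$. Then for every $\lambda>1$ there is a quasiconformal homeomorphism $g$ of $\oC$ with $g=F_1$ on $Z$ and $G_g\leq\lambda\sigma$ almost everywhere.
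\end{lemma}

\noindent{\bf Proof.} Put $P=F_1(Z)$, and let ${\cal F}$ be the class of maps $g$ for which $g\circ F_1^{-1}$ is trivial. Let $\lambda_0$ be the infimum of those $\lambda\geq1$ for which some $g\in{\cal F}$ has $G_g\leq\lambda\sigma$. We must show that $\lambda_0=1$. If every $F_j$ is $M$-quasiconformal, then $M^{-1}I\leq\sigma\leq MI$, and the choice $g=F_1$ gives $\lambda_0\leq M^2$.

Take $\lambda\in(\lambda_0,2M^2]$ and $g\in{\cal F}$ with $G_g\leq\lambda\sigma$. Then $g$ is $2M^3$-quasiconformal, so the maps $k_j=F_j\circ g^{-1}$ are trivial and $2M^4$-quasiconformal. Put $S=\sum\alpha_jG_{k_j}$. By (\ref{chain}) we have $\sigma=Dg^t(S\circ g)Dg/J_g$. Thus for every quasiconformal $k$ and every constant $c$,
\begin{equation}\label{equiv}
G_{k\circ g}\leq c\,\sigma\quad\Longleftrightarrow\quad G_k\leq c\,S .
\end{equation}
In particular $I\leq\lambda S$. By (\ref{Gmu}), for unit vectors $e$,
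\[ \langle Se,e\rangle=1+m+2\re(\beta\bar e^{\,2}), \]
where
\[ m=\sum\alpha_j(\IK_{k_j}-1)\geq0,\qquad \beta=\sum\frac{\alpha_j\,\mu_{k_j}}{1-|\mu_{k_j}|^2} . \]
Summing (\ref{RS}) over $j$ gives $2|\int\beta\phi|\leq\int m|\phi|$ for all $\phi\in{\cal Q}(P)$. So $m\phi\mapsto2\int\beta\phi$ is a well defined linear functional of norm at most $1$ on a subspace of $L^1(\IC)$. By the Hahn--Banach theorem there is $\omega$ with $\|\omega\|_\infty\leq1$ and $2\int\beta\phi=\int\omega m\phi$ for all $\phi\in{\cal Q}(P)$.

Set $\nu=\beta-\omega m/2$. Then $\nu$ annihilates ${\cal Q}(P)$, it is bounded in terms of $M$, and
\[ 1+2\re(\nu\bar e^{\,2})\leq1+m+2\re(\beta\bar e^{\,2})=\langle Se,e\rangle . \]
For $0<t<t_1$, apply (\ref{var}) to $t\nu$. By (\ref{Gmu}), the resulting trivial map $k$ satisfies
\[ \langle G_ke,e\rangle\leq1+2t\re(\nu\bar e^{\,2})+Ct^2\leq1-t+Ct^2+t\langle Se,e\rangle, \]
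where $t_1<1$ and $C$ depend only on $M$ and $P$. Using $I\leq\lambda S$ and (\ref{equiv}), we obtain
\[ G_{k\circ g}\leq\big((1-t+Ct^2)\lambda+t\big)\,\sigma,\qquad k\circ g\in{\cal F}. \]
Letting $\lambda$ decrease to $\lambda_0$ gives
\[ \lambda_0\leq\max\big\{1,\;\lambda_0-t(\lambda_0-1)+C\lambda_0t^2\big\},\qquad 0<t<t_1 . \]
For small $t$ this is impossible unless $\lambda_0=1$. \hfill$\Box$

\section{Pinning and smoothing}\label{local}

Lemma \ref{average} controls a map only on a finite set, and the map it produces is not smooth. The two lemmas of this section deal with these points.

For a disk $D$ we write $sD$ for the concentric disk with $s$ times the radius. We fix disks $D_1,D_2,\dots$ such that $\overline{2D_i}\subset\Omega$, the family $\{2D_i\}$ is locally finite in $\Omega$, and the disks $\frac12D_i$ cover $\Omega$. We shall use the following consequence of degree theory. If embeddings converge locally uniformly on a domain to an embedding, then their inverses converge locally uniformly on the image of the limit.

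\begin{lemma}\label{pin}
Let $f$ be as in Theorem \ref{moll}, let $D$ be one of the disks $D_i$, and let $L,\gamma>0$. There is a finite set $Z\subset D$ of points of differentiability of $f$ with the following property. Every quasiconformal homeomorphism $g$ of $\oC$ with $g=f$ on $Z$ and $\int_D\IK_g\leq L$ satisfies $|g-f|<\gamma$ on $\frac12D$.
\end{lemma}

\noindent{\bf Proof.} Let $a_1,a_2,\dots$ be a dense sequence in $D$ of points of differentiability. Suppose that $g_n=f$ at $a_1,\dots,a_n$ and that $\int_D\IK_{g_n}\leq L$. It suffices to prove that $g_n\to f$ locally uniformly in $D$. For this we show that $H_n=g_n^{-1}\to h$ locally uniformly in $f(D)$.

Fix $z_0\in D$, put $w_0=f(z_0)$, and take $\delta>0$ with $\overline{\ID(z_0,2\delta)}\subset D$. The continuous function $u_n=\min\{\max\{|H_n-z_0|,\delta\},2\delta\}$ satisfies
\begin{equation}\label{dir}
\int|\nabla u_n|^2\leq\int_{g_n(D)}|DH_n|^2=2\int_D\IK_{g_n}\leq2L .
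\end{equation}
From the dense sequence choose $a$ and $b$ with $0<|a-z_0|<\delta$ and $|b-z_0|>2\delta$. Let $R=\min\{|f(a)-w_0|,|f(b)-w_0|\}$, and take $s<R$ so small that
\[ \frac{\delta^2}{2\pi}\log\frac Rs>2L . \]
Choose a third point $a'$ of the sequence with $|a'-z_0|<\delta$ and $|f(a')-w_0|<s$.

For large $n$ we have $g_n=f$ at $a,a',b$. The connected set $g_n(\ID(z_0,\delta))$, on which $u_n=\delta$, then meets every circle $|w-w_0|=t$ with $s<t<R$. The connected set $g_n(\oC\setminus\ID(z_0,2\delta))$, on which $u_n=2\delta$, contains $f(b)$. If it met $\ID(w_0,s)$, it would also meet all these circles. The integral of $|\nabla u_n|^2$ along almost every one of them would then be at least $\delta^2/(2\pi t)$, contradicting (\ref{dir}).

Hence $|H_n-z_0|<2\delta$ on $\ID(w_0,s)$ for all large $n$. Since $\delta$ is arbitrary, $H_n(w_n)\to h(w_0)$ whenever $w_n\to w_0$. This is the required convergence. \hfill$\Box$

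\begin{lemma}\label{smooth}
Let $g_0:\Omega\to\IC$ be a locally quasiconformal embedding with $G_{g_0}\leq\Sigma$ almost everywhere, where $\Sigma$ is a continuous field of positive definite matrices. Let $\gamma:\Omega\to(0,\infty)$ be continuous. Then there is a $C^\infty$ embedding $g$ with $J_g>0$, $|g-g_0|<\gamma$ and $G_g\leq(1+\gamma)\Sigma$ in $\Omega$.
\end{lemma}

\noindent{\bf Proof.} Put $\gamma_i=(1-2^{-i})\gamma$ and $\Sigma_i=(1+\gamma_i)\Sigma$. We construct locally quasiconformal embeddings $g_i$ with
\[ g_i=g_{i-1}\mbox{ off }2D_i,\qquad|g_i-g_0|\leq\gamma_i,\qquad G_{g_i}\leq\Sigma_i\ \mbox{ a.e.}, \]
such that $g_i$ is a local $C^\infty$-diffeomorphism on $\frac12D_i$ and on every open set where $g_{i-1}$ is one. The sequence is then locally eventually constant, and its limit is the required map.

Suppose $g_{i-1}$ is given and let $\mu$ be its Beltrami coefficient. Take $\chi\in C_0^\infty(D_i)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\frac12D_i$. Put
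\[ \mu_n(z)=(1-\chi(z))\,\mu(z)+\chi(z)\int_\ID\mu(z+y/n)\,\rho(y)\,dy . \]
Then $\mu_n\to\mu$ almost everywhere, and $\mu_n$ is smooth on $\frac12D_i$ and on every open set where $\mu$ is smooth. By (\ref{Gmu}), the tensor with coefficient $\kappa$ is at most a given positive definite matrix $\Pi$ exactly when
\[ |e+\kappa\bar e|^2+|\kappa|^2\langle\Pi e,e\rangle\leq\langle\Pi e,e\rangle\quad\mbox{for all unit }e . \]
This is a closed convex condition on $\kappa$. For large $n$ we have $\Sigma_{i-1}(z')\leq\Sigma_i(z)$ whenever $z\in D_i$ and $|z'-z|\leq1/n$. So the tensor with coefficient $\mu_n$ is at most $\Sigma_i$.

Let $X=g_{i-1}(\supp\chi)$. Let $k_n$ be the principal quasiconformal map of $\IC$, conformal off $X$, for which $k_n\circ g_{i-1}$ has coefficient $\mu_n$. The coefficients of the $k_n$ are uniformly bounded away from $1$ in modulus and tend to $0$ almost everywhere. Hence $k_n$ tends to the identity uniformly, and in $C^1$ on compact subsets of $\IC\setminus X$, see \cite{AIM}.

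Take $\zeta\in C_0^\infty(g_{i-1}(2D_i))$ equal to $1$ on an open neighbourhood $V$ of $X$, and put
\[ \tilde k_n(w)=w+\zeta(w)\,(k_n(w)-w). \]
This map equals $k_n$ on $V$. It is smooth off $X$, and on $\IC\setminus V$ its derivative tends uniformly to $I$. For large $n$ it is thus a local homeomorphism which is the identity outside a compact set, and so a homeomorphism of $\IC$.

Put $g_i=\tilde k_n\circ g_{i-1}$, with $n$ large. On $g_{i-1}^{-1}(V)$ its coefficient is $\mu_n$. Elsewhere it is $g_{i-1}$ followed by a smooth map whose dilatation is as close to $1$ as we please, and it equals $g_{i-1}$ off $2D_i$. This gives both required inequalities. Finally, a quasiconformal map is a $C^\infty$-diffeomorphism on any open set where its coefficient is $C^\infty$, see \cite{AIM}. This gives the required smoothness. \hfill$\Box$

\section{Mollification; proof of Theorem \ref{moll}}\label{proofmoll}

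We use the following two results.

\begin{itemize}
\item \cite[Theorem 1.1]{IKO}. If $h:\Omega'\to\Omega$ is a sense-preserving homeomorphism in $W^{1,2}_{loc}$, then there are $C^\infty$-diffeomorphisms $h_n$ of $\Omega'$ onto $\Omega$ with $h_n-h\to0$ uniformly and $\|Dh_n-Dh\|_{L^2(\Omega')}\to0$.
\item \cite[Chapter II, \S8]{LV}. A quasiconformal map of a domain agrees, on any given compact subset, with a quasiconformal homeomorphism of $\oC$.
\end{itemize}

We may assume that $\eps(z)\leq\min\{1,\frac12\dist(f(z),\partial\Omega')\}$. Then any embedding $g$ with $|g-f|<\eps$ is a proper map of $\Omega$ into $\Omega'$. Its image is open and closed in $\Omega'$, so $g$ is onto.

\medskip\noindent{\bf The marked points.} Apply Lemma \ref{pin} to each $D_i$, with
\[ L_i=4\int_{2D_i}\IK_f,\qquad \gamma=\tfrac12\inf_{D_i}\eps , \]
to obtain finite sets $Z_i\subset D_i$. We may assume that each has at least four points. Their union $Z$ is locally finite in $\Omega$.

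For each $a\in Z$ choose a disk $N_a$ centred at $a$, so that the closed disks $\overline{2N_a}$ lie in $\Omega$, are disjoint, and form a locally finite family. Choose a disk $B_a=\ID(f(a),b_a)$ with $\overline{B_a}\subset f(\frac12N_a)$. The $B_a$ are disjoint. As $f$ is differentiable at $a$, there is $\Lambda_a$ with $|f(z)-f(a)|\leq\Lambda_a|z-a|$ on $N_a$.

\medskip\noindent{\bf The radius function.} Put $c=1/200$. Cover $\Omega$ by the disks $2N_a$ and by relatively compact open sets which miss all the $\overline{N_a}$. A subordinate partition of unity gives compactly supported smooth functions $\chi_l$, each of which is constant on each $N_a$. Put $r=(\sum_l s_l\chi_l)^2$. If the numbers $s_l>0$ are small enough, then $r$ is a radius function with the following properties.
\begin{enumerate}
\item[(a)] $r\leq\eps$ and $|\nabla r|\leq c\sqrt r$.
\item[(b)] $\overline{\ID(z,r(z))}\subset2D_i$ for $z\in D_i$.
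\item[(c)] On $N_a$ the function $r$ is a constant $r_a$, which is less than half the radius of $N_a$ and satisfies $\Lambda_ar_a<c\,b_a\sqrt{r_a}$.
\end{enumerate}
Extended by zero, $r$ is $c$-Lipschitz on $\IC$. So for $|y|\leq1$ the map
\[ \psi_y(z)=z+r(z)\,y \]
is a bi-Lipschitz homeomorphism of $\IC$ which preserves $\Omega$, and its Jacobian is at least $\frac12$. Define
\[ \Sigma=(G_f)_r+\tfrac12\sqrt r\,(\IK_f)_r\,I . \]
By (b) and a change of variables,
\begin{equation}\label{L1}
\int_{D_i}\tfrac12\,{\rm tr}\,\Sigma\leq2\int_{D_i}(\IK_f)_r\leq L_i .
\end{equation}

\begin{lemma}\label{compact}
Let $E\subset\Omega$ be compact and contain $D_1$. There is a quasiconformal homeomorphism $g$ of $\oC$ with $g=f$ on $Z\cap E$ and $G_g\leq\Sigma$ almost everywhere on $E$.
\end{lemma}

\noindent{\bf Proof.} Let $h_n$ be the diffeomorphisms of \cite{IKO} for $h=f^{-1}$, and put $f_n=h_n^{-1}$. Then $f_n\to f$ locally uniformly. Let $E'$ be the compact set $\bigcup_{|y|\leq1}\psi_y(E)$.

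The kernels $x\mapsto r(z)^{-2}\rho((x-z)/r(z))$, for $z\in E$, are uniformly bounded, equicontinuous and supported in $E'$. Apply (\ref{push}) to $f_n$ and to $f$ with these kernels as $\chi$. Since $h_n\to h$ uniformly and $Dh_n\to Dh$ in $L^2_{loc}$, we find that
\begin{equation}\label{unif}
(G_{f_n})_r\to(G_f)_r\quad\mbox{uniformly on }E .
\end{equation}
Taking traces gives the same for $(\IK_{f_n})_r$.

Let $n$ be so large that for each of the finitely many $a\in Z\cap E$, and all $|y|\leq1$,
\begin{equation}\label{close}
h_n(\overline{B_a})\subset\tfrac12N_a,\qquad|f_n(\psi_y(a))-f(a)|<c\,b_a\sqrt{r_a}.
\end{equation}
The second requirement can be met because of (c). Fix $\zeta\in C_0^\infty(\ID)$ with $\zeta=1$ on $\frac12\ID$ and $|\nabla\zeta|\leq4$. Put
\[ \theta_{n,y}(w)=w+\sum_{a\in Z\cap E}\big(f(a)-f_n(\psi_y(a))\big)\,\zeta\Big(\frac{w-f(a)}{b_a}\Big). \]
This map takes $f_n(\psi_y(a))$ to $f(a)$, and it is the identity off the disks $B_a$. On $B_a$ the operator norm of $D\theta_{n,y}-I$ is at most $4c\sqrt{r_a}$. So $\theta_{n,y}$ is a diffeomorphism, and its dilatation on $B_a$ is at most $1+10c\sqrt{r_a}$.

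Let $F_n$ be a quasiconformal homeomorphism of $\oC$ equal to $f_n$ near $E'$, and put
\[ F_{n,y}=\theta_{n,y}\circ F_n\circ\psi_y . \]
These maps are quasiconformal, they equal $f$ on $Z\cap E$, and they depend continuously on $y$. Hence for fixed $n$ they are isotopic relative to $Z\cap E$.

We next estimate their tensors at a point $z\in E$. Write $x=c\sqrt{r(z)}$. If $f_n(\psi_y(z))\in B_a$ for some $a\in Z\cap E$, then $\psi_y(z)\in\frac12N_a$ by (\ref{close}). As $\psi_y$ is injective and acts on $N_a$ as the translation by $r_ay$, this forces $z\in N_a$, so that $r(z)=r_a$. In every case, then, the dilatation of $\theta_{n,y}$ at $f_n(\psi_y(z))$ is at most $1+10x$.

By (a), the operator norm of $D\psi_y(z)-I$ is at most $x$, and $\det D\psi_y(z)\geq1-x$. Let $G$ and $\IK$ be the values of $G_{f_n}$ and $\IK_{f_n}$ at $\psi_y(z)$. Since $G\leq2\IK I$ and $x\leq1/200$, the chain rule gives
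\[ G_{F_{n,y}}(z)\leq\frac{1+10x}{1-x}\big(G+2(2x+x^2)\IK I\big)\leq G+30x\,\IK I . \]
Therefore
\[ G_{F_{n,y}}(z)\leq T_n(z,y):=G_{f_n}(\psi_y(z))+\tfrac14\sqrt{r(z)}\;\IK_{f_n}(\psi_y(z))\,I . \]

By (\ref{unif}), the integrals $\int T_n(z,y)\rho(y)\,dy$ converge uniformly on $E$ to $\Sigma-\frac14\sqrt r\,(\IK_f)_rI$. The subtracted coefficient has a positive minimum on $E$. Moreover $T_n$ is continuous on $E\times\overline\ID$, so for fixed $n$ its integral is a uniform limit of finite convex combinations. We can therefore choose $n$, points $y_j$, convex weights $\alpha_j$ and a number $\lambda>1$ with
\[ \lambda\sum_j\alpha_jT_n(z,y_j)\leq\Sigma(z),\qquad z\in E . \]
Lemma \ref{average}, applied to the maps $F_{n,y_j}$ and the set $Z\cap E$, gives $g$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{moll}.} Apply Lemma \ref{compact} to a compact exhaustion $E_m$ of $\Omega$, obtaining maps $g_m$. Once $D_i\subset E_m$, we have $g_m=f$ on $Z_i$, and $\int_{D_i}\IK_{g_m}\leq L_i$ by (\ref{L1}). Lemma \ref{pin} then gives $|g_m-f|<\eps/2$ on $\frac12D_i$.

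So on each relatively compact subdomain of $\Omega$ the $g_m$ are eventually uniformly bounded. They are also uniformly quasiconformal there, because $\Sigma$ is continuous. A subsequence converges locally uniformly in $\Omega$ to a map $g_0$ with $|g_0-f|\leq\eps/2$. Since $g_0=f$ on $Z$, it is not constant. Hence it is a locally quasiconformal embedding.

We claim that $G_{g_0}\leq\Sigma$ almost everywhere. Fix $\lambda>1$ and $z_0\in\Omega$. Put $\Pi=\lambda\Sigma(z_0)$, and take a disk $U$ about $z_0$, relatively compact in $\Omega$, on which $\Sigma\leq\Pi\leq\lambda^2\Sigma$. Write $\Pi=b\,G_\ell$, where $\ell$ is a linear map and $b=\sqrt{\det\Pi}$. By (\ref{chain}), the inequality $G_{g_m}\leq\Pi$ on $U$ says that $g_m\circ\ell^{-1}$ is $b$-quasiconformal on $\ell(U)$. This property passes to the limit, so $G_{g_0}\leq\Pi\leq\lambda^2\Sigma$ almost everywhere on $U$. Cover $\Omega$ by countably many such disks and let $\lambda\to1$ to obtain the claim.

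Finally apply Lemma \ref{smooth} with $\gamma=\min\{\eps/2,\sqrt r/5\}$. Since $\Sigma\leq\frac52(\IK_f)_rI$, the resulting smooth embedding $g$ satisfies (\ref{pointwise}). It maps $\Omega$ onto $\Omega'$ by the remark made above on the size of $\eps$. \hfill$\Box$

\section{Convergence of the energies; proof of Theorem \ref{main}}\label{proofmain}

Let $f$ and $\mA$ be as in Theorem \ref{main}. We call a diffeomorphism $g$ of $\Omega$ onto $\Omega'$ an {\em $\eps$-approximation} if it satisfies (\ref{pointwise}) for some radius function $r\leq\eps$.

\begin{lemma}\label{conv}
Let $D$ be one of the disks $D_i$. Suppose that $g_j$ is an $\eps_j$-approximation and that $\sup_D\eps_j\to0$. Put $H_j=g_j^{-1}$. Then
\[ \mA(\IK_{g_j})\to\mA(\IK_f)\quad\mbox{and}\quad\log J_{g_j}\to\log J_f\quad\mbox{in }L^1(\tfrac12D), \]
$Dg_j\to Df$ in $L^q(\frac12D)$, and $DH_j\to Dh$ in $L^2(f(\frac12D))$.
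\end{lemma}

\noindent{\bf Proof.} It is enough to find, in every subsequence, a further subsequence for which the conclusion holds. So we pass to subsequences freely. Let $r_j$ be the radius functions. For large $j$, the operators $u\mapsto u_{r_j}$ from $L^1(2D)$ to $L^1(D)$ have norm at most $2$. Approximating by continuous functions, we see that
\begin{equation}\label{mollconv}
u_{r_j}\to u\ \mbox{ in }L^1(D)\quad\mbox{for every }u\in L^1(2D).
\end{equation}

\medskip\noindent{\em The distortion.} By (\ref{mollconv}), we may assume that the upper bounds for $G_{g_j}$ in (\ref{pointwise}) converge to $G_f$ almost everywhere in $D$. At such a point $z$, every limit point of $G_{g_j}(z)$ is positive definite, is at most $G_f(z)$, and has determinant $1$. It must therefore equal $G_f(z)$. So $\IK_{g_j}\to\IK_f$ almost everywhere in $D$.

Fix $z\in D$, and write $r=r_j(z)$ and $t=(\IK_f)_{r_j}(z)$. Taking traces in (\ref{pointwise}) gives $\IK_{g_j}(z)\leq(1+\sqrt r)\,t$. By Jensen's inequality,
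\[ \mA(t)\leq(\mA(\IK_f))_{r_j}(z)\leq\omega_j\,r^{-2}, \]
where
\[ \omega_j=\|\rho\|_\infty\sup_{z'\in D}\int_{\ID(z',r_j(z'))}\mA(\IK_f)\;\to\;0 . \]
Thus $\sqrt r\leq\omega_j^{1/4}\mA(t)^{-1/4}$. The second condition in (\ref{growth}) says that the derivative of $\mA(s)^{-1/4}$ is at least $-c_1/(4s)$. Integrating from $t$ to $(1+\sqrt r)t$, we get
\[ \mA\big((1+\sqrt r)t\big)^{-1/4}\geq\mA(t)^{-1/4}-\frac{c_1}4\sqrt r\geq\Big(1-\frac{c_1}4\omega_j^{1/4}\Big)\mA(t)^{-1/4}. \]
Hence, for large $j$,
\[ \mA(\IK_{g_j})\leq2\,(\mA(\IK_f))_{r_j}\quad\mbox{in }D . \]
The right side converges in $L^1(D)$ by (\ref{mollconv}). It follows that $\mA(\IK_{g_j})\to\mA(\IK_f)$ in $L^1(D)$. By the first condition in (\ref{growth}), the functions $\IK_{g_j}^p$ are uniformly integrable on $D$, and $\IK_{g_j}\to\IK_f$ in $L^1(D)$.

\medskip\noindent{\em The inverse mappings.} Since $g_j\to f$ uniformly on $D$, we have $H_j\to h$ locally uniformly in $f(D)$. For non-negative $\chi\in C_0(D)$, formula (\ref{push}) gives
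\[ \int\chi(H_j)|DH_j|^2=2\int\chi\,\IK_{g_j}\;\to\;2\int\chi\,\IK_f=\int\chi(h)|Dh|^2 . \]
For large $j$ the functions $\chi(H_j)$ are supported in a fixed compact subset of $f(D)$. It follows first that $DH_j\to Dh$ weakly in $L^2_{loc}(f(D))$. Then $\sqrt{\chi(H_j)}\,DH_j$ converges weakly to $\sqrt{\chi(h)}\,Dh$ and the norms converge, so the convergence is strong. Therefore
\begin{equation}\label{strong}
DH_j\to Dh\quad\mbox{in }L^2_{loc}(f(D)).
\end{equation}

\medskip\noindent{\em The derivatives.} Let $\Theta\in C_0(D\times GL^+)$. The function $(z,B)\mapsto\Theta(z,B^{-1})\det B$, extended by zero to $\det B\leq0$, is continuous with compact support. So (\ref{cov}) and (\ref{strong}) give
\begin{equation}\label{young}
\int_D\Theta(z,Dg_j)\,dz\to\int_D\Theta(z,Df)\,dz .
\end{equation}
This implies that $Dg_j\to Df$ in measure on $D$. Indeed, by Lusin's theorem there are a compact set $X\subset D$, with $|D\setminus X|$ as small as we please, and a continuous matrix function $A_0$ on $D$ such that $A_0=Df\in GL^+$ on $X$. Given $\gamma>0$, take $\Theta$ with $0\leq\Theta\leq1$, equal to $1$ on the graph of $Df|_X$, and supported in $\{|A-A_0(z)|<\gamma\}$. Then (\ref{young}) gives
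\[ \limsup_j\big|\{z\in D:|Dg_j-Df|\geq\gamma\}\big|\leq2|D\setminus X| . \]

For measurable $X\subset D$, H\"older's inequality gives
\[ \int_X|Dg_j|^q=\int_X(2\IK_{g_j}J_{g_j})^{\frac p{p+1}}\leq\Big(\int_X(2\IK_{g_j})^p\Big)^{\frac1{p+1}}\,|g_j(D)|^{\frac p{p+1}} . \]
So $|Dg_j|^q$ is uniformly integrable on $D$, and Vitali's theorem gives $Dg_j\to Df$ in $L^q(D)$.

\medskip\noindent{\em The Jacobians.} Since $J_f>0$ almost everywhere, $\log J_{g_j}\to\log J_f$ in measure. The positive parts are bounded by $2|Dg_j|$, so they are uniformly integrable. For the negative parts we use
\[ \int_{\frac12D\cap\{J_{g_j}<t^{-2}\}}\log\frac1{J_{g_j}}\,dz=\int_{g_j(\frac12D)\cap\{J_{H_j}>t^2\}}J_{H_j}\log J_{H_j}\,dw,\qquad t>1 . \]
For large $j$, the sets $g_j(\frac12D)$ are covered by finitely many fixed squares $Q$ with $\overline{2Q}\subset f(D)$. It suffices to show that the integral of $J_{H_j}\log J_{H_j}$ over $Q\cap\{J_{H_j}>t^2\}$ tends to $0$ as $t\to\infty$, uniformly in $j$.

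Since $J_{H_j}>0$, integration by parts against a cut-off function and the Sobolev--Poincar\'e inequality give, as in \cite{Mu},
\[ \frac1{|Q'|}\int_{Q'}J_{H_j}\leq C\Big(\frac1{|2Q'|}\int_{2Q'}|DH_j|^{4/3}\Big)^{3/2} \]
for every dyadic subsquare $Q'$ of $Q$. So the dyadic maximal function of $J_{H_j}$ on $Q$ is at most
\[ \Gamma_j=C\big({\cal M}({\bf 1}_{2Q}|DH_j|^{4/3})\big)^{3/2}, \]
where ${\cal M}$ is the Hardy--Littlewood maximal operator. By (\ref{strong}) and the boundedness of ${\cal M}$ on $L^{3/2}$, the sequence $\Gamma_j$ converges in $L^1(Q)$.

The means of $J_{H_j}$ over $Q$ are bounded. For $s$ greater than all of them, the Calder\'on--Zygmund decomposition gives
\[ \int_{Q\cap\{J_{H_j}>s\}}J_{H_j}\leq4s\,\big|Q\cap\{\Gamma_j>s\}\big| . \]
Divide by $s$ and integrate over $s>t$. Since $\log J\leq2\log(J/t)$ when $J>t^2$, we obtain for large $t$
\[ \int_{Q\cap\{J_{H_j}>t^2\}}J_{H_j}\log J_{H_j}\leq8\int_Q(\Gamma_j-t)^+ . \]
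The right side tends to $0$ as $t\to\infty$, uniformly in $j$. Vitali's theorem now completes the proof. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{main}.} Fix $j$. For an $\eps$-approximation $g$, let $e_i(g)$ be the sum of the integrals in (ii) and (iii), with $g$ in place of $f_j$, taken over $\frac12D_i$ and $f(\frac12D_i)$. The weight $\eta$ is bounded on $D_i$. By Lemma \ref{conv}, arguing by contradiction, there is $\gamma_i>0$ such that $e_i(g)<2^{-i}/j$ whenever $\eps\leq\gamma_i$ on $D_i$.

Take positive continuous functions $\delta$ on $\Omega$ and $\delta'$ on $\Omega'$ which are at most $1/j$ and tend to $0$ at the boundary. Since the $D_i$ are locally finite and $h$ is continuous, there is a positive continuous function $\eps\leq\delta$ such that $\eps\leq\gamma_i$ on each $D_i$, and
\[ |w-f(z)|<\eps(z)\quad\Longrightarrow\quad w\in\Omega'\ \mbox{ and }\ |h(w)-z|<\delta'(w). \]
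Let $f_j$ be an $\eps$-approximation, as given by Theorem \ref{moll}. Then $|f_j-f|<\delta$, and taking $w=f_j(z)$ shows that $|h_j-h|<\delta'$. This is (i). Since the disks $\frac12D_i$ cover $\Omega$, the integrals in (ii) and (iii) add up to at most $\sum_ie_i(f_j)\leq1/j$. \hfill$\Box$

\section{Variational problems; proofs of Theorems \ref{lav} and \ref{stored}}

\noindent{\bf Proof of Theorem \ref{lav}.} Let $f$ be a member of the class with finite energy. Since $1/\eta$ is locally bounded, Theorem \ref{main} applies. By (i), each $f_j$ extends continuously to $\overline\Omega$ with $f_j=f_0$ on $\partial\Omega$. The extension is a bijection onto $\overline{\Omega'}$, and so a homeomorphism. By (ii), $\mE_{\mA,\eta}(f_j)\to\mE_{\mA,\eta}(f)$. Thus the infimum over diffeomorphisms is at most $\mE_{\mA,\eta}(f)$, and the two infima agree. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{stored}.} By (ii) and (iii), $W_0(Df_j)\to W_0(Df)$ in $L^1(\Omega)$. Every subsequence has a further subsequence along which $Df_j\to Df$ almost everywhere. Along it $W(Df_j)\to W(Df)$ almost everywhere, and $|W(Df_j)|\leq CW_0(Df_j)$. The dominated convergence theorem, in the form with majorants converging in $L^1$, gives the result. \hfill$\Box$

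\medskip

For the function (\ref{example}) we take $\mA(t)=t^p$. Since $\log^+\det A\leq\frac14|A|^q+C$, the functions $W+C'$ and $W_0$ are comparable for a suitable constant $C'$. On a bounded domain, therefore, finiteness of $\int W(Df)$ is exactly the hypothesis of Theorem \ref{stored}.

\medskip

\noindent{\bf Remark.} Theorem \ref{lav} allows energy inequalities to be checked on smooth competitors alone. For example, let $h$ be a homeomorphism of $\overline\ID$ of finite distortion, with $J_h>0$ almost everywhere and $\int\mA(\IK_h)J_h<\infty$. Suppose that its Ahlfors--Hopf differential $\mA'(\IK_h)\,h_w\overline{h_{\bar w}}$ is holomorphic and integrable. Martin and Yao \cite{MY3} show that $\int\mA(\IK_h)J_h\leq\int\mA(\IK_H)J_H$ for each homeomorphism $H$ of finite distortion with the same boundary values, provided that $J_H>0$ almost everywhere and $H^{-1}\circ h\in W^{1,1}_{loc}$. Both provisos hold when $H$ is a diffeomorphism in $\ID$. So under (\ref{growth}) the inequality extends to the inverse of every competitor of finite energy in Theorem \ref{lav}.

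\end{document}
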